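# The SLE$_\kappa(\rho)$ decompositions of SLE: sharp range, classification and dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhan introduced the notion of an SLE$_\kappa(\rho)$ decomposition of chordal SLE$_\kappa$ and established it for $\rho=\kappa-8$ and $\rho=-8$. We determine exactly when it exists, for every $\kappa>0$, allowing complex $\rho$ and including the critical case. We show that the resulting measures are all the conformally covariant measures on the curve with locally finite intensity. We compute their dimensions and deduce the almost sure joint spectrum of harmonic measure and winding at the tip.

## 1. Introduction

### 1.1 Setting

Fix $\kappa>0$. Let $\Omega$ be the space of continuous $W:[0,\infty)\to\mathbb R$ with $W_0=0$, with the locally uniform topology and canonical filtration $(\mathcal F_t)$. Write $W^{(t)}=W_{t+\cdot}-W_t$. Let $\mathbb P$ be the law of $\sqrt\kappa$ times a Brownian motion, with expectation $\mathbb E$.

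For $z\in\mathbb H$ solve $\partial_tg_t(z)=2/(g_t(z)-W_t)$, $g_0(z)=z$, up to its lifetime $T_z$. Put
$$H_t=\{z:T_z>t\},\quad Z_t=g_t-W_t,\quad Y_t=\operatorname{Im}Z_t,\quad \Upsilon_t=Y_t/|g_t'|,\quad f_t=Z_t^{-1}.$$
Arguments and complex powers are defined by $\arg Z_t\in(0,\pi)$, $\log g_t'=-\int_0^t2Z_r^{-2}dr$ and $\log f_t'=-(\log g_t')\circ f_t$.

Under $\mathbb P$ the chain is generated by a continuous curve $\gamma$, the SLE$_\kappa$ curve [RS, LSW]. That is, $H_t$ is the unbounded component of $\mathbb H\setminus\gamma[0,t]$, and $f_t$ extends continuously to $\overline{\mathbb H}$ with $f_t(0)=\gamma(t)$.

Call $\rho=\rho_1+i\rho_2$ *admissible* if $\rho_1\le\kappa/2-4$. For such $\rho$, let $\mathbb Q_z$ be the law on $\Omega$ of the solution of
$$dW_t=\sqrt\kappa\,dB_t-\mathbf 1_{t<T_z}\operatorname{Re}\frac{\rho}{Z_t(z)}\,dt .$$
Lemma 4 shows that this is well defined. For real $\rho$ it is Zhan's extended SLE$_\kappa(\rho)$ through $z$. The imaginary part of $\rho$ makes the curve spiral into $z$, as in the radial processes of [MS]. Set
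$$G(z)=|z^{\rho/\kappa}|(\operatorname{Im}z)^{|\rho|^2/(8\kappa)},\qquad \zeta=\frac{\rho_1}{\kappa}+\frac{|\rho|^2}{8\kappa},\qquad \beta=\frac{\rho(\rho+8-2\kappa)}{8\kappa},$$
$$M_t(z)=\mathbf 1_{t<T_z}|g_t'(z)^\beta|\,G(Z_t(z)),\qquad \Psi_t(U)=\int_UM_t\,dA,$$
where $dA$ is area measure. The function $G$ is homogeneous of degree $\zeta$. Finally let
$$\mathbf Q(dW,dz)=G(z)\,dA(z)\,\mathbb Q_z(dW).$$

In the terminology of [Z, Definition 4.1], SLE$_\kappa$ *admits an SLE$_\kappa(\rho)$ decomposition* if the image of $\mathbf 1_U(z)\mathbf Q$ under $(W,z)\mapsto(W,T_z)$ is $\mathbb P\otimes d\Theta(U)$ for an increasing adapted process $\Theta(U)$. As in [Z], it suffices to treat Borel sets $U\Subset\mathbb H$; for other sets the kernel $d\Theta(U)$ is defined by exhaustion.

### 1.2 Previous results

The main theorem of Zhan [Z] gives the decomposition for $\rho=\kappa-8$, $\kappa<8$. It extends Field's result [F] for $\kappa\le4$. Here $\Theta$ is the natural parametrization, constructed in [LS, LZ] and identified with Minkowski content in [LR]. Zhan also treats $\rho=-8$, which gives capacity time, and remarks that the uniform integrability needed for other $\rho$ is very difficult to prove in general.

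Apart from the trivial case $\rho=0$, $\kappa\ge8$, I know of no other interior weight that has been settled. The later decompositions in [Z2] concern Minkowski content on the boundary. Characterizations by covariance are known for the natural parametrization [LS, Be].

Johansson Viklund and Lawler [JL] proved the almost sure multifractal spectrum at the tip, and Gwynne, Miller and Sun [GMS] proved it in the bulk. Neither theorem includes winding. Duplantier and Binder [DB] predicted the joint bulk spectrum of harmonic measure and winding. Aru [A] computed exponential moments of the winding near a fixed point.

### 1.3 New results

Define
$$\omega_\rho=\frac{\rho_2}{\kappa-4-\rho_1},\qquad \alpha_\rho=\frac{(1+\omega_\rho^2)(\kappa-4-\rho_1)}{\kappa-8-2\rho_1},$$
$$h=h(\rho)=\frac{\rho_1^2(1+\omega_\rho^2)}{8(\kappa-8-2\rho_1)}+\frac{(\kappa-4)^2\omega_\rho^2}{8\kappa}.$$
When $\rho_1=\kappa/2-4$ we set $\alpha_\rho=\infty$. The first term of $h$ is then $\infty$ if $\kappa\ne8$, and $0$ if $\kappa=8$.

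**Theorem 1 (sharp range).** *Let $\kappa>0$ and let $\rho$ be admissible.*

*(a) If $h(\rho)<2$, there is an a.s. unique locally finite measure $\mu=\mu_W^\rho$ on $\mathbb H$, measurable in $W$, such that*
$$\mathbb P(dW)\,\mu_W^\rho(dz)=G(z)\,dA(z)\,\mathbb Q_z(dW).\tag{1.1}$$
*It is carried by $\gamma$. For Borel $U\Subset\mathbb H$, the process $\Psi(U)$ is of class D, the process $\Theta_t(U)=\mu\{z\in U:T_z\le t\}$ is continuous and adapted, and*
$$\Psi_t(U)+\Theta_t(U)=\mathbb E[\mu(U)\mid\mathcal F_t].$$
*In particular SLE$_\kappa$ admits an SLE$_\kappa(\rho)$ decomposition.*

*(b) If $h(\rho)\ge2$, there is an event of $\mathbb P$-probability one that is $\mathbb Q_z$-null for every $z$. In particular no decomposition exists.*

For real $\rho$, the decomposition therefore exists if and only if
$$\boxed{\,|\rho+16|<4\sqrt{\kappa+8}\quad\text{or}\quad(\kappa,\rho)=(8,0).\,}$$
Zhan's two cases are two points of this interval. By uniqueness, $\mu^{\kappa-8}$ and $\mu^{-8}$ are constant multiples of natural length and capacity time.

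The next theorem shows that complex weights give the complete family. A *covariant measure* with exponents $(\tilde\zeta,\tilde\beta)\in\mathbb R\times\mathbb C$ is a measure $\nu_W$ on $\mathbb H$, measurable in $W$, with the following properties.

* **(C1)** $\mathbb E\nu$ is nonzero and finite on compact subsets of $\mathbb H$, and $\nu$ is a.s. carried by $\gamma$.
* **(C2)** For each $c>0$, a.s. $\nu_{cW(\cdot/c^2)}(cU)=c^{2+\tilde\zeta}\nu_W(U)$ for all Borel $U$.
* **(C3)** For each $t$, the restriction of $\nu$ to $\mathbb H\setminus H_t$ is $\mathcal F_t$-measurable up to null sets. Also, a.s., for all Borel $\varphi\ge0$,
$$\int_{H_t}\varphi\,d\nu_W=\int_{\mathbb H}\varphi(f_t(w))\,|f_t'(w)^{2-\tilde\beta}|\,\nu_{W^{(t)}}(dw).$$

**Theorem 2 (classification).** *The covariant measures are exactly the measures $c\mu^\rho$ with $c>0$, $\rho$ admissible and $h(\rho)<2$. The exponents of $\mu^\rho$ are $(\zeta,\beta)$.*

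For $z\in\gamma\cap\mathbb H$ define, when the limits exist,
$$\alpha(z)=\lim_{t\uparrow T_z}\frac{\log Y_t(z)}{\log\Upsilon_t(z)},\qquad \omega(z)=\lim_{t\uparrow T_z}\frac{\arg g_t'(z)}{\log(1/\Upsilon_t(z))}.$$
These are the exponent of harmonic measure from infinity and the winding rate, as the tip approaches $z$.

**Theorem 3 (dimensions).**

*(a) If $h(\rho)<2$, then a.s. $\mu^\rho\neq0$, and for $\mu^\rho$-a.e. $z$,*
$$\lim_{r\to0}\frac{\log\mu^\rho(B(z,r))}{\log r}=2-h(\rho),\qquad\alpha(z)=\alpha_\rho,\qquad\omega(z)=\omega_\rho.$$

*(b) Fix real $\alpha,\omega$ with $2\alpha>1+\omega^2$, and put*
$$F(\alpha,\omega)=\frac{(\kappa+4)^2}{8\kappa}+\Big(1-\frac4\kappa\Big)\alpha-\frac{\kappa\alpha^2}{8(2\alpha-1-\omega^2)}.$$
*Almost surely, $\{z:\alpha(z)=\alpha,\ \omega(z)=\omega\}$ has Hausdorff and packing dimension $F(\alpha,\omega)$ if this number is positive, and is empty if it is negative.*

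*(c) For $\kappa\le8$ and fixed $\omega$, the same holds for $\{z:\omega(z)=\omega\}$, with $1+\kappa/8-2\omega^2/\kappa$ in place of $F$.*

The function $F(\alpha,0)$ is the spectrum of [JL], although their sets are defined differently. The dependence on $\omega$ follows the scaling law of [DB]. Krusell, Wang and Wu [KWW] speculated that conditioning SLE on a point of given winding rate produces SLE with spiral. The case $\rho=\kappa-8+4i\omega$ of (1.1) is a precise statement in that direction.

**Method.** We avoid two-point estimates. Instead we bound $\Psi_t$ under $\mathbb Q_z$, following the size-biasing idea of Lyons, Pemantle and Peres [LPP]. The main new step is Lemma 6: soon after the curve passes a given scale around $z$, the mass outside that scale can grow only by a constant factor. The existence of the curve is the only substantial theorem about SLE that we use.

## 2. One marked point

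### 2.1 Change of measure

For $t<T_z$, Itô's formula gives
$$d\log Z=(2-\tfrac\kappa2)Z^{-2}dt-Z^{-1}dW,\qquad d\log Y=-2|Z|^{-2}dt.$$
Using $2(\operatorname{Re}u)^2=\operatorname{Re}u^2+|u|^2$, we obtain
$$d\log M_t(z)=-\frac1\kappa\operatorname{Re}\frac\rho{Z_t}\,dW_t-\frac1{2\kappa}\Big(\operatorname{Re}\frac\rho{Z_t}\Big)^2dt.\tag{2.1}$$
Apply Girsanov's theorem up to $n\wedge\inf\{t:|Z_t|\le1/n\}$ and let $n\to\infty$. For each stopping time $\tau$ and $\mathcal F_\tau$-measurable $X\ge0$, this gives
$$G(z)\,\mathbb Q_z[X;\tau<T_z]=\mathbb E[XM_\tau(z);\tau<T_z].\tag{2.2}$$

Thus $M(z)$ and $\Psi(U)$, for $U\Subset\mathbb H$, are nonnegative $\mathbb P$-supermartingales. Each $M_t(w)$ is right-continuous, so Fatou's lemma gives $\Psi_t\le\liminf_{r\downarrow t}\Psi_r$. Suprema over $[\tau,\infty)$ can therefore be taken over a countable dense set. For $\mathcal F_\tau$-measurable $U\Subset\mathbb H$, the maximal inequality gives, on $\{\tau<\infty\}$,
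$$\mathbb P\Big[\sup_{t\ge\tau}\Psi_t(U)>\lambda\Psi_\tau(U)\,\Big|\,\mathcal F_\tau\Big]\le1/\lambda.\tag{2.3}$$

The family $(\mathbb Q_z)$ is covariant under Brownian scaling. It is also Markov: given $\mathcal F_t$, the law of $W^{(t)}$ is $\mathbb Q_{Z_t(z)}$ on $\{t<T_z\}$ and $\mathbb P$ on $\{T_z\le t\}$.

### 2.2 Radial time

By Koebe's theorem, $\Upsilon_t(z)$ is within a factor $2$ of $\operatorname{dist}(z,\partial H_t)$. Hence, if $W$ generates a curve,
$$z\in\gamma\iff T_z<\infty\text{ and }\Upsilon_{T_z-}(z)=0\iff T_z<\infty\text{ and }\gamma(T_z)=z.\tag{2.4}$$
For the forward implications, note that $z=\gamma(t)$ forces $t\ge T_z$ and $z\in\overline{H_t}\setminus H_{T_z}\subset\partial H_{T_z}$.

Fix $z$ and put $y=\operatorname{Im}z$. Let $\sigma_s$ be the time at which $\Upsilon_t(z)=ye^{-s}$, or $\infty$ if there is none. Put $\theta_s=\arg Z_{\sigma_s}(z)$. The Loewner equation gives $ds=4\sin^2\theta\,|Z|^{-2}dt$ and
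$$d\log Y=-\tfrac12(1+\cot^2\theta)ds,\quad d\log|g'|=\tfrac12(1-\cot^2\theta)ds,\quad d\arg g'=\cot\theta\,ds.\tag{2.5}$$
Write $G(z)=y^\zeta\phi(\arg z)$, where $\phi(\theta)=(\sin\theta)^{-\rho_1/\kappa}e^{-\rho_2\theta/\kappa}$. Then, deterministically,
$$L_s:=\log\frac{M_{\sigma_s}(z)}{G(z)}=\log\frac{\phi(\theta_s)}{\phi(\theta_0)}+\int_0^sv(\theta_r)\,dr,\tag{2.6}$$
where
$$v=v_{\zeta,\beta}=-\tfrac\zeta2(1+\cot^2\theta)+\tfrac{\operatorname{Re}\beta}2(1-\cot^2\theta)-\operatorname{Im}\beta\,\cot\theta.\tag{2.7}$$
In terms of $\rho$,
$$v=-\frac{\rho_1}8-\frac{\rho_2^2}{8\kappa}+\frac{\rho_2(\kappa-4-\rho_1)}{4\kappa}\cot\theta-\frac{\rho_1(\rho_1+8-\kappa)}{8\kappa}\cot^2\theta.\tag{2.8}$$

We use two standard facts [K, Chapter 23] about the diffusion
$$d\theta_s=\frac{\sqrt\kappa}2\,d\hat B_s+\frac\kappa8\,\frac{p'}p(\theta_s)\,ds,\tag{2.9}$$
where $p$ is smooth and positive on $(0,\pi)$.

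* **(D1)** Suppose $\int p=1$ and $1/p$ is nonintegrable at both endpoints. Then $\theta$ never hits an endpoint and is positive recurrent with invariant density $p$. The stationary process is mixing. Since $\theta_1$ has a density, the ergodic theorem holds from every starting point, also for path functionals under integer shifts.
* **(D2)** If $\int_0^1p(x)^{-1}\int_x^1p(u)\,du\,dx<\infty$, then $\theta$ hits $0$ in finite time with positive probability (Feller's test).

**Lemma 4.** *Let $\rho$ be admissible. Under $\mathbb Q_z$, a.s. $T_z<\infty$, the limit $W_{T_z-}$ exists, and $\Upsilon_{T_z-}(z)=0$. The angle solves (2.9) with the probability density*
$$p(\theta)\propto(\sin\theta)^ae^{-b\theta},\qquad a=\tfrac2\kappa(\kappa-4-\rho_1)\ge1,\quad b=\tfrac2\kappa\rho_2.$$
*Almost surely,*
$$\frac1s\int_0^s\cot\theta_r\,dr\to\omega_\rho,\qquad\frac1{2s}\int_0^s(1+\cot^2\theta_r)\,dr\to\alpha_\rho,\qquad\frac{L_s}s\to h.\tag{2.10}$$
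*If $h<\infty$, then $v$ is $p$-integrable and $\int vp=h$.*

*Proof.* We begin as in [Z, Appendix A]. In the time $du=|Z|^{-2}dt$ we have $Y=ye^{-2u}$, and $V=\operatorname{arcsinh}(\cot\arg Z)$ satisfies
$$dV=\sqrt\kappa\,d\tilde B_u+\big[(\rho_1+4-\tfrac\kappa2)\tanh V+\rho_2\operatorname{sech}V\big]du.$$
The drift is bounded and $|Z|=Y\cosh V$. So $|Z|$ stays bounded above and below on bounded $u$-intervals, and $u\to\infty$ as $t\uparrow T_z$.

For any $\varepsilon>0$, the outward drift is at most $\varepsilon$ once $|V|$ is large. Looking back to the last visit to a large interval gives
$$|V_u|\le C_\varepsilon+2\sqrt\kappa\max_{[0,u]}|\tilde B|+\varepsilon u.$$
Hence $|Z|=e^{-2u+o(u)}$. It follows that $T_z=\int|Z|^2du<\infty$ and that $g_t(z)$ has finite total variation $2\int|Z|\,du$. Since $Z_t\to0$, the process $W_t=g_t(z)-Z_t$ converges.

Taking imaginary parts in $d\log Z$ gives
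$$d\theta=\tfrac{\sqrt\kappa}2d\hat B+\tfrac14[(\kappa-4-\rho_1)\cot\theta-\rho_2]\,ds,$$
which is (2.9). By (D1), $u=\frac14\int_0^s\sin^{-2}\theta_r\,dr$ is finite for finite $s$. Therefore $s\to\infty$ as $t\uparrow T_z$.

The identity $\int p'=0$ shows that $\cot\theta$ has $p$-mean $b/a=\omega_\rho$. If $a>1$, the identity $\int(p\cot\theta)'=0$ shows that its variance is $(1+\omega_\rho^2)/(a-1)$. If $a=1$, its variance is infinite. The first two limits in (2.10) follow.

Put $q=(\rho_1\cot\theta+\rho_2)/(2\sqrt\kappa)$. The same two moments give $\frac12\int q^2p=h$. By (2.1),
$$L_s=-\int_0^sq(\theta_r)\,d\hat B_r+\frac12\int_0^sq(\theta_r)^2dr.$$
The ergodic theorem and the strong law for continuous local martingales give $L_s/s\to h$, also when $h=\infty$.

If $h<\infty$, then $a>1$ or $\rho_1=0$, so $v$ is integrable by (2.8). Evaluating (2.6) along times with $\theta_s=\pi/2$ gives $\int vp=h$. ∎

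When $t=\sigma_s<\infty$, let
$$D_s=\big\{w\in H_t:|Z_t(w)-Z_t(z)|\le\tfrac12|Z_t(w)-\overline{Z_t(z)}|\big\}.$$
This is a closed hyperbolic ball about $z$ in $H_t$, of fixed radius.

**Lemma 5.** *The sets $D_s$ decrease in $s$, and*
$$B(z,\tfrac49ye^{-s})\subset D_s\subset\overline B(z,4ye^{-s}).$$
*There is $C_0=C_0(\kappa,\rho)$ such that $C_0^{-1}\le M_t(w)/M_t(z)\le C_0$ for all $w\in D_s$ and $t\le\sigma_s$.*

*Proof.* Monotonicity is the Schwarz–Pick lemma. The inclusions follow from the growth theorem, since the conformal radius is $2ye^{-s}$.

By monotonicity, $Z_t(w)$ and $Z_t(z)$ are at bounded hyperbolic distance in $\mathbb H$. Their moduli are therefore comparable, and so are their imaginary parts. Integrating the distortion bound $|f_t''/f_t'|(\xi)\le4/\operatorname{Im}\xi$ along the geodesic bounds $|\log g_t'(w)-\log g_t'(z)|$. ∎

## 3. The mass seen from the marked point

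**Lemma 6 (freezing).** *There is $C_1=C_1(\kappa,\rho)\ge1$ with the following property. For every $z$, $\mathbb Q_z$-a.s. there are integers $\ell(k)\ge k$ with $\ell(k)/k\to1$ such that, for all integers $k\ge0$,*
$$M_t(w)\le C_1M_{\sigma_{\ell(k)}}(w)\qquad\text{for all }w\in\mathbb H\setminus D_k,\ \ t\in[\sigma_{\ell(k)},T_z).$$

*Proof.* **Step 1: a deterministic bound.** For $t<T_z$ put
$$R_t=\sqrt{T_z-t}+\max_{t\le r\le T_z}|W_r-W_t|.$$
Suppose $w\in H_t$ and $\Delta:=|Z_t(w)|\ge10R_t$. For $r\in[t,T_z]$, as long as $|Z(w)|$ has stayed at least $\Delta/2$, the Loewner equation gives
$$|Z_r(w)-Z_t(w)|\le R_t+4R_t^2/\Delta<\Delta/4.$$
So this bound holds throughout $[t,T_z]$, and $\int_t^{T_z}2|Z_r(w)|^{-2}dr<1$. Consequently $\log Z_r(w)$, $\log Y_r(w)$ and $\log g_r'(w)$ have bounded oscillation on that interval. Thus, for a suitable $C_1$,
$$M_r(w)\le C_1M_{r'}(w)\qquad(r,r'\in[t,T_z]).\tag{3.1}$$

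**Step 2: a stationary event.** Let $E_k^n$ be the event that $M_t(w)\le C_1M_{\sigma_{k+n}}(w)$ for all $w\notin D_k$ and $t\in[\sigma_{k+n},T_z)$. It is measurable, because a failure can be detected at rational $w$ and $t$.

By (2.5), the path $(\theta_{k+s})_{s\ge0}$ determines $Z_{\sigma_k}(z)$ and the increments of $W$ on $[\sigma_k,T_z)$, up to a common Brownian scaling. Moreover,
$$M_{t+r}(w)[W]=|g_t'(w)^\beta|\,M_r(Z_t(w))[W^{(t)}]\qquad(w\in H_t),$$
and $G$ is homogeneous. Hence $E_k^n=\{\theta_{k+\cdot}\in\mathcal E^n\}$ for a set of paths $\mathcal E^n$ that depends on neither $k$ nor $z$.

**Step 3: some $\mathcal E^n$ has positive stationary probability.** By Lemma 4, $R_0<\infty$ a.s. under every $\mathbb Q_\xi$. By scaling, there are $c<\infty$ and a set $I\subset(0,\pi)$ of positive measure such that
$$\mathbb Q_\xi[R_0\le c|\xi|]>0\quad\text{whenever }\arg\xi\in I.$$
Let $N(z)\in\mathcal F_1$ be the event that $T_z>1$, that $\arg Z_1(z)\in I$, and that
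$$\{w\in H_1:|Z_1(w)|\le10c|Z_1(z)|\}\subset B(z,\tfrac49\operatorname{Im}z).$$

We have $\mathbb P[\gamma(1)\in\mathbb H]>0$, since otherwise scaling and continuity would force $\gamma\subset\mathbb R$. On this event, continuity of $f_1$ at $0$ shows that $N(z)$ occurs for every $z=f_1(\xi)$ with $\arg\xi\in I$ and $|\xi|$ small enough. These points form a set of positive area. By Fubini's theorem, $\mathbb P[N(z)]>0$ for a set of $z$ of positive area. For such $z$, (2.2) gives $\mathbb Q_z[N(z)]>0$.

By the Markov property at time $1$, with positive $\mathbb Q_z$-probability both $N(z)$ and $R_1\le c|Z_1(z)|$ hold. Then every $w\in H_1\setminus D_0$ satisfies $|Z_1(w)|>10R_1$, so (3.1) applies from time $1$. For $w\notin H_1$, $M_t(w)$ vanishes from time $1$. Hence $E_0^n$ occurs whenever $\sigma_n\ge1$, which is true for large $n$.

So $\bigcup_n\mathcal E^n$ has positive probability for a set of initial angles of positive measure. Since $p>0$, the claim follows.

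**Step 4.** Fix such an $n$. By the ergodic theorem, the integers $j$ for which $E_j^n$ occurs have a positive limiting density. The least such $j=j(k)\ge k$ therefore satisfies $j(k)/k\to1$. Since $D_{j(k)}\subset D_k$, we may take $\ell(k)=j(k)+n$. ∎

**Proposition 7.** *Suppose $h<2$. For every $z$, the following hold $\mathbb Q_z$-a.s.*

1. *For every $d<2-h$, $\ \sup_{t<T_z}\Psi_t(B(z,r))=o(r^d)$ as $r\to0$.*
2. *For every Borel $U\Subset\mathbb H$, $\ \sup_{t<T_z}\Psi_t(U)<\infty$.*

*Proof.* Fix $0<\varepsilon<(2-h)/5$ and put $n_k=\lceil(1+\varepsilon)k\rceil$. By Lemma 5, (2.10) and $h\ge0$,
$$\sup_{t\le\sigma_k}\Psi_t(D_k)\le e^{(h-2)k+o(k)}.\tag{3.2}$$
Let $J_k\in\mathcal F_{\sigma_{n_k}}$ be the event that $\sigma_{n_k}<\infty$ and
$$\sup_{\sigma_k\le t\le\sigma_{n_k}}\Psi_t(D_k)>e^{4\varepsilon k}\Psi_{\sigma_k}(D_k),\qquad M_{\sigma_{n_k}}(z)\le e^{3\varepsilon k}M_{\sigma_k}(z).$$
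Using (2.2), then (2.3), then (2.2) again,
$$G(z)\mathbb Q_z[J_k]\le e^{3\varepsilon k}\,\mathbb E[M_{\sigma_k}(z);J_k]\le e^{-\varepsilon k}\,\mathbb E[M_{\sigma_k}(z);\sigma_k<\infty]=e^{-\varepsilon k}G(z).$$
So only finitely many $J_k$ occur. The second inequality defining $J_k$ holds for all large $k$, by (2.10) and $h<2$. Hence the first one eventually fails. Together with (3.2), this gives
$$\sup_{t\le\sigma_{n_k}}\Psi_t(D_k)\le e^{(h-2+5\varepsilon)k}\quad\text{for large }k.$$

For large $k$ we also have $\ell(k+1)\le n_k$. Lemma 6 then gives
$$\sup_{t<T_z}\Psi_t(D_k\setminus D_{k+1})\le C_1e^{(h-2+5\varepsilon)k}.$$
Summing over these shells gives $\sup_{t<T_z}\Psi_t(D_k)=O(e^{(h-2+5\varepsilon)k})$. Since $\varepsilon$ can be arbitrarily small, Lemma 5 yields the first assertion.

For the second, take $k$ large. Lemma 6 gives
$$\sup_{t<T_z}\Psi_t(U)\le\sup_{t<T_z}\Psi_t(D_k)+C_1\sup_{t\le\sigma_{\ell(k)}}\Psi_t(U).$$
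The last supremum is a.s. finite by (2.3), because $\mathbb Q_z\ll\mathbb P$ on every $\mathcal F_{\sigma_n}$ by (2.2). A compact exhaustion of $\mathbb H$ handles all $U$ at once. ∎

## 4. Proof of Theorem 1

The next lemma is a form of the classical energy inequality for potentials.

**Lemma 8.** *For Borel $U\Subset\mathbb H$ and $\lambda>0$, the measure*
$$\mathbf Q\Big[W\in\cdot\,,\ z\in U,\ \sup_{t<T_z}\Psi_t(U)\le\lambda\Big]$$
*has a density $N_{U,\lambda}$ with respect to $\mathbb P$, and $\mathbb EN_{U,\lambda}^2\le2\lambda\Psi_0(U)$.*

*Proof.* Write $\Psi=\Psi(U)$. For $\delta>0$ and $j\ge0$ put
$$\Delta_j=\Psi_{j\delta}-\mathbb E[\Psi_{(j+1)\delta}\mid\mathcal F_{j\delta}]\ge0,\qquad I_j=\mathbf 1\{\Psi_{j\delta}\le\lambda\},\qquad N^\delta=\sum_jI_j\Delta_j.$$
Since $\mathbb E[\sum_{i\ge j}\Delta_i\mid\mathcal F_{j\delta}]\le\Psi_{j\delta}$,
$$\mathbb E(N^\delta)^2\le2\,\mathbb E\sum_jI_j\Delta_j\Psi_{j\delta}\le2\lambda\Psi_0.$$

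Under $\mathbf Q$, define $J$ by $J\delta<T_z\le(J+1)\delta$. For bounded $\mathcal F_{j\delta}$-measurable $X$, (2.2) gives $\mathbf Q[X;z\in U,J=j]=\mathbb E[X\Delta_j]$.

Let $\widetilde W^\delta$ follow $W$ until time $J\delta$ and then continue with the increments $W^{(T_z)}$. These increments have law $\mathbb P$ and are independent of $(z,W_{\cdot\wedge T_z})$. For bounded continuous $\Phi\ge0$ on $\Omega$, the Markov property of $\mathbb P$ therefore gives
$$\mathbf Q[\Phi(\widetilde W^\delta)I_J;z\in U]=\mathbb E[\Phi N^\delta]\le\sqrt{2\lambda\Psi_0}\,\|\Phi\|_{L^2(\mathbb P)}.$$

As $\delta\to0$, $\widetilde W^\delta\to W$ locally uniformly. Also $I_J=1$ on $\{\sup_{t<T_z}\Psi_t\le\lambda\}$. By Fatou's lemma, the integral of $\Phi$ against the measure in the statement obeys the same bound. Bounded continuous functions are dense in $L^2(\mathbb P)$ and determine finite measures, so the Riesz representation theorem finishes the proof. ∎

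### Part (a)

Let $\lambda\to\infty$ in Lemma 8. By Proposition 7, the $W$-marginal of $\mathbf 1_U(z)\mathbf Q$ is absolutely continuous with respect to $\mathbb P$.

Partition $\mathbb H$ into countably many such sets $U$ and disintegrate with respect to $W$. This gives an a.s. unique kernel $\mu$ satisfying (1.1). It is locally finite because $\mathbb E\mu=G\,dA$. By Lemma 4 and (2.4), a.s. $\gamma(T_z)=z$ for $\mu$-a.e. $z$.

The variable $\Theta_t(U)$ is the density of $\mathbf Q[W\in\cdot\,,z\in U,T_z\le t]$. Under this measure $W^{(t)}$ is independent of $\mathcal F_t$ and has law $\mathbb P$. So the density is $\mathcal F_t$-measurable up to null sets.

For finite stopping times $\tau$, (1.1) and (2.2) give
$$\Psi_\tau(U)=\mathbb E[\mu(U\cap H_\tau)\mid\mathcal F_\tau]\le\mathbb E[\mu(U)\mid\mathcal F_\tau].$$
This proves the class D property and the martingale identity. Pushing (1.1) forward under $(W,z)\mapsto(W,T_z)$ gives Zhan's decomposition.

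A jump of $\Theta(U)$ at time $t$ would be an atom of $\mu$ at $\gamma(t)$. Continuity therefore follows from the next estimate: a.s.,
$$\liminf_{r\to0}\frac{\log\mu(B(z,r))}{\log r}\ge2-h\quad\text{for }\mu\text{-a.e. }z.\tag{4.1}$$

To prove (4.1), fix a compact $K\subset\mathbb H$ and $0<d'<d<2-h$. For large $n$ let
$$K_n=\Big\{z\in K:\sup_{t<T_z}\Psi_t(B(z,2^{1-j}))\le2^{-jd}\text{ for all }j\ge n\Big\},\qquad\mu_n=\mu|_{K_n}.$$
By Proposition 7 and (1.1), $\bigcup_nK_n$ carries $\mu|_K$.

If $S$ is a half-open dyadic square of side $2^{-j}$ with $j\ge n$, then (1.1) gives $\mu_n(S)\le N_{S\cap K,\,2^{-jd}}$ a.s. By Lemma 8,
$$\mathbb E\int\mu_n(B(z,2^{-j}))\,\mu_n(dz)\le9\,\mathbb E\sum_S\mu_n(S)^2\le18\cdot2^{-jd}\,\Psi_0(K).$$
Multiply by $2^{jd'}$ and sum over $j\ge n$. It follows that a.s. $\mu_n(B(z,r))=O(r^{d'})$ for $\mu_n$-a.e. $z$. By the Besicovitch density theorem, $\mu_n(B(z,r))/\mu(B(z,r))\to1$ for $\mu_n$-a.e. $z$. Letting $n\to\infty$, $d'\uparrow2-h$ and $K\uparrow\mathbb H$ proves (4.1).

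### Part (b)

By (2.3), the event
$$\Omega_0=\{\sup_t\Psi_t(K)<\infty\text{ for all compact }K\subset\mathbb H\}$$
has $\mathbb P$-probability one. Lemma 5 gives $\Psi_{\sigma_s}(D_0)\ge c(z)e^{L_s-2s}$ with $c(z)>0$. It therefore suffices to show that $\limsup(L_s-2s)=\infty$, $\mathbb Q_z$-a.s. For $h>2$ this follows from (2.10).

Suppose $h=2$. Let $S_1$ be the first time $\theta$ hits $\pi/2$. Let $S_{n+1}$ be its first return to $\pi/2$ after the first visit to $\pi/3$ following $S_n$. By (2.6), $L_{S_n}-2S_n$ is a random walk with i.i.d. steps
$$\xi_n=\int_{S_n}^{S_{n+1}}(v(\theta_s)-2)\,ds.$$
By positive recurrence and the cycle formula for the invariant measure, the steps are integrable, with mean $\mathbb Q_z[S_2-S_1]\int(v-2)p=0$.

We check that the steps are not a.s. zero. By (2.8), $v$ is constant only for $\rho\in\{0,\kappa-8\}$, and then $v=-\rho/8<2$. So $v-2$ is a nonzero polynomial in $\cot\theta$. It is therefore bounded away from zero on some interval inside $(\pi/3,\pi/2)$. By the support theorem, with positive probability a cycle stays in $[\pi/4,3\pi/4]$, spends at least any prescribed time in that interval, and spends time at most $1$ outside it. For a long enough prescribed time, such a cycle has $\xi_n\neq0$.

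A nondegenerate mean-zero random walk has limit superior $+\infty$. Hence $\mathbb Q_z[\Omega_0]=0$ for every $z$. ∎

## 5. Proof of Theorem 2

### The measures $\mu^\rho$ are covariant

Property (C1) and the first part of (C3) were proved above. Property (C2) follows from the scaling of $(\mathbb Q_z)$, the homogeneity of $G$ and uniqueness in (1.1).

For the second part of (C3), let $X\ge0$ be $\mathcal F_t$-measurable and let $\Phi\ge0$ be measurable on $\Omega$. By (2.2), the Markov property and the substitution $z=f_t(w)$,
$$\mathbf Q[X\Phi(W^{(t)})\varphi(z);T_z>t]=\mathbb E\Big[X\int\varphi(f_t(w))|f_t'(w)^{2-\beta}|\,\mathbb Q_w[\Phi]\,G(w)\,dA(w)\Big].$$
Apply (1.1) to $W$ on the left, and to the independent path $W^{(t)}$ on the right. The two sides of the identity in (C3) then have the same expectation against every $X\Phi(W^{(t)})$, so they agree a.s.

### Every covariant measure has this form

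Let $\nu$ be covariant with exponents $(\tilde\zeta,\tilde\beta)$, and put $m=\mathbb E\nu$.

**Step 1: the intensity.** As in [LS], we derive a differential equation for $m$. For $\varphi\in C_c^\infty(\mathbb H)$, (C3) gives
$$\Xi_t:=\int\varphi(f_t(w))|f_t'(w)^{2-\tilde\beta}|\,m(dw)=\mathbb E\Big[\int_{H_t}\varphi\,d\nu\,\Big|\,\mathcal F_t\Big].\tag{5.1}$$
Since $H_t\supset\{\operatorname{Im}z>2\sqrt t\}$, the process $\Xi$ is a continuous martingale on $[0,\delta^2]$ for small $\delta$.

Let $\tau=\delta^2\wedge\inf\{t:|W_t|=\delta\}$. The Loewner equation gives, locally uniformly and with deterministic constants,
$$f_\tau(w)=w+W_\tau-2\tau/w+O(\delta^3),\qquad\log f_\tau'(w)=2\tau/w^2+O(\delta^3).$$
The integrand of $\Xi_\tau$ is supported in a fixed compact subset of $\mathbb H$. Also $\mathbb EW_\tau=0$ and $\mathbb EW_\tau^2=\kappa\mathbb E\tau\asymp\delta^2$. Expanding $\mathbb E\Xi_\tau=\Xi_0$ and letting $\delta\to0$ gives
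$$\int\Big[\frac\kappa2\varphi_{xx}-\frac2w\cdot\nabla\varphi+\operatorname{Re}\frac{4-2\tilde\beta}{w^2}\,\varphi\Big]dm=0,$$
where $2/w$ is viewed as a planar vector field. Thus, in the sense of distributions,
$$\frac\kappa2m_{xx}+\frac2w\cdot\nabla m-\operatorname{Re}\frac{2\tilde\beta}{w^2}\,m=0.\tag{5.2}$$

By (C2), $m=(\operatorname{Im}w)^{\tilde\zeta}\chi(\arg w)$ for a nonnegative nonzero distribution $\chi$ on $(0,\pi)$. With the notation (2.7), equation (5.2) becomes
$$\frac\kappa8\chi''+\frac{\kappa-4}4\cot\theta\,\chi'+v_{\tilde\zeta,\tilde\beta}\,\chi=0.\tag{5.3}$$
So $\chi$ is smooth. It is strictly positive, since a zero would be a double zero. Write $m=\tilde G\,dA$.

**Step 2: the law seen from a marked point.** Disintegrate
$$\mathbb P(dW)\nu_W(dz)=\tilde G(z)\,dA(z)\,\tilde{\mathbb Q}_z(dW).$$
By (5.2), $\tilde M_t=|g_t'(z)^{\tilde\beta}|\tilde G(Z_t(z))$ is a local martingale on $[0,T_z)$. By (5.1), for a.e. $z$ the analogue of (2.2) holds for $\tilde G,\tilde M,\tilde{\mathbb Q}_z$ at all rational times. This determines the law of $W|_{[0,T_z)}$ under $\tilde{\mathbb Q}_z$: by Girsanov's theorem, $W$ has drift $-\kappa(\partial_x\log\tilde G)(Z_t)$.

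The angle therefore solves (2.9) with $p=\psi^2$, where $\psi=\chi\,(\sin\theta)^{1-4/\kappa}$. By (C1) and (2.4), radial time a.s. runs to infinity. So this diffusion never hits $0$ or $\pi$.

**Step 3: solving the equation.** Equation (5.3) takes the form
$$\psi''=(c_2\sin^{-2}\theta+c_1\cot\theta+c_0)\psi$$
with real constants $c_i$. Both endpoints are regular singular points with indicial equation $n(n-1)=c_2$. Positivity of $\psi$ forces the roots to be real. Let $n\ge1/2$ be the larger one.

By the Frobenius method there are two possibilities near $0$:

* $\psi$ is $\theta^n$ times an analytic function;
* $\psi\asymp\theta^{1-n}$ (if $n>1/2$), or $\psi\asymp\theta^{1/2}\log(1/\theta)$ (if $n=1/2$).

In the second case $\int_0^1\psi(x)^{-2}\int_x^1\psi(u)^2\,du\,dx<\infty$. By (D2), this contradicts Step 2. So the first case holds at $0$, and likewise at $\pi$.

The function $\psi_0=(\sin\theta)^ne^{c_1\theta/(2n)}$ solves the same equation with some constant $c_0'$ in place of $c_0$. The Wronskian $\psi_0^2(\psi/\psi_0)'$ tends to $0$ at both endpoints and has derivative $(c_0-c_0')\psi\psi_0$. Hence $c_0=c_0'$ and $\psi=c\psi_0$ for some $c>0$.

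Thus $\chi=c\phi$ for the admissible weight
$$\rho_1=\kappa-4-\kappa n,\qquad\rho_2=-\kappa c_1/(2n).$$
Since $M(z)$ is a local martingale before $T_z$, the function $\phi$ also solves (5.3) with $v_{\zeta,\beta}$. The three functions of $\theta$ in (2.7) are linearly independent. Therefore $(\tilde\zeta,\tilde\beta)=(\zeta,\beta)$ and $\tilde G=cG$. In particular, for a.e. $z$, the laws $\tilde{\mathbb Q}_z$ and $\mathbb Q_z$ agree up to $T_z$.

**Step 4: after $T_z$.** Consider $\mathbb P(dW)\nu_W(dz)$ restricted to $\{T_z\le t\}$. By the first part of (C3), $W^{(t)}$ has law $\mathbb P$ and is independent of $(z,W|_{[0,t]})$. Approximate $T_z$ from above by dyadic times. In the limit, $W^{(T_z)}$ has law $\mathbb P$ and is independent of $(z,W_{\cdot\wedge T_z})$.

Hence $\mathbb P(dW)\nu_W(dz)=c\,\mathbf Q$. Theorem 1(b) forces $h(\rho)<2$, and uniqueness in Theorem 1(a) gives $\nu=c\mu^\rho$. ∎

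## 6. Proof of Theorem 3

**An upper bound.** Fix an admissible $\rho$ with $h<\infty$, and let
$$\Lambda=\Big\{z\in\gamma\cap\mathbb H:\liminf_{k\to\infty}\frac1k\log\max_{t\le\sigma_k(z)}M_t(z)\ge h\Big\}.$$
We claim that a.s. $\Lambda$ has packing dimension at most $2-h$ if $h\le2$, and is empty if $h>2$.

Fix $\varepsilon>0$ and a compact $K\subset\mathbb H$. The set $\Lambda\cap K$ is covered by the sets
$$\Lambda_n=\Big\{z\in\gamma\cap K:\max_{t\le\sigma_k(z)}M_t(z)\ge e^{(h-\varepsilon)k}\text{ for all }k\ge n\Big\}.$$
By Lemma 5, for $k\ge n$ the $c_Ke^{-k}$-neighbourhood of $\Lambda_n$ lies in
$$V_k=\{w\in K':\sup_tM_t(w)\ge C_0^{-1}e^{(h-\varepsilon)k}\}.$$
Here $c_K>0$ and the compact set $K'\subset\mathbb H$ depend only on $K$.

By the maximal inequality for $M(w)$, the expected area of $V_k$ is $O(e^{-(h-\varepsilon)k})$. By the Borel–Cantelli lemma, its area is eventually at most $e^{-(h-2\varepsilon)k}$. So every nonempty $\Lambda_n$ has upper box dimension at most $2-h+2\varepsilon$, and every $\Lambda_n$ is empty if this number is negative. Letting $\varepsilon\to0$ and $K\uparrow\mathbb H$ proves the claim.

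**Part (a).** The event $\{\mu\ne0\}$ has positive probability. By (C2) it is invariant under Brownian scaling, which is ergodic for $\mathbb P$. So it has probability one.

By (1.1), (2.5) and (2.10), $\mu$-a.e. $z$ lies in $\Lambda$ and satisfies $\alpha(z)=\alpha_\rho$ and $\omega(z)=\omega_\rho$. A measure carried by a set of packing dimension at most $2-h$ has upper local dimension at most $2-h$ almost everywhere [Fa, Chapters 2 and 10]. Together with (4.1), this proves (a).

By the mass distribution principle, every set carrying $\mu$ has Hausdorff dimension at least $2-h$.

**Parts (b) and (c).** For (b), put $\eta=2\alpha-1-\omega^2>0$ and choose
$$\rho=\kappa-4-\frac{\kappa\alpha}\eta(1-i\omega).$$
Then $\rho_1<\kappa/2-4$, $\alpha_\rho=\alpha$, $\omega_\rho=\omega$, and
$$h=\frac{\rho_1^2\eta+(\kappa-4)^2\omega^2}{8\kappa}=2-F(\alpha,\omega).$$
For (c), choose $\rho=\kappa-8+4i\omega$, which is admissible because $\kappa\le8$. Then $\omega_\rho=\omega$ and $2-h=1+\kappa/8-2\omega^2/\kappa$.

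In both cases, if $h<2$ then the set in question carries $\mu^\rho$. This gives the lower bound. It remains to show, for any value of $h$, that the set is contained in $\Lambda$.

Let $z$ be a point of the set. By (2.5), $\int_0^s\cot\theta_r\,dr=\omega s+o(s)$. In case (b), the time average of $\cot^2\theta$ also converges to its $p$-mean. In case (c), the $\cot^2\theta$ term of (2.8) vanishes. So in both cases
$$\frac1s\int_0^sv(\theta_r)\,dr\to\int vp=h.$$
Since $\int_{k-1}^k\cot\theta_r\,dr=o(k)$, the mean value theorem gives $s_k\in[k-1,k]$ with $|\cot\theta_{s_k}|=o(k)$. Then $\log\phi(\theta_{s_k})=O(\log k)$, and (2.6) gives $L_{s_k}=hk+o(k)$. Hence $z\in\Lambda$. ∎
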